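\documentclass[11pt, oneside]{article}
\usepackage[scale=0.72]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\def\B{\mathbf B}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\D{\partial}
\def\Ga{\Gamma}
\def\al{\alpha}
\def\om{\omega}
\def\si{\sigma}
\def\eps{\epsilon}
\def\Aut{\operatorname{Aut}}
\def\inter{\operatorname{int}}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\hd}{hd}

\title{Ends and homological dimension of\\ complex-hyperbolic Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

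\begin{document}
\maketitle

\begin{abstract}
Let $\Ga$ be a torsion-free discrete group of automorphisms of the unit ball $\B^n\subset\C^n$, $n\ge2$. We prove that if $\Ga$ is of type $F_n$ (for $n=2$, finitely presented), then $\B^n/\Ga$ has at most one end of infinite volume, and this end carries the whole fundamental group. Consequently, $\Ga$ is a uniform lattice, or has a cusp of full rank, or has homological dimension at most $2n-2$. We also deduce that no lattice in $\mathrm{PSL}(2,\C)$ is isomorphic to a discrete subgroup of $\mathrm{PU}(2,1)$.
\end{abstract}

A basic problem about complex-hyperbolic Kleinian groups, the discrete subgroups $\Ga$ of $\Aut(\B^n)\cong\mathrm{PU}(n,1)$, is to find out how function theory on the quotient $M_\Ga=\B^n/\Ga$ restricts its topology, and hence which groups can occur. Suppose that $n\ge 2$ and that $\Ga$ is torsion-free. If $\Ga$ is convex-cocompact and is not a lattice, then $M_\Ga$ is the interior of a compact strongly pseudoconvex manifold, and so it has only one end \cite[Prop. 11]{DK}. Dey and Kapovich \cite{DK} proved that it is even Stein when the critical exponent $\delta(\Ga)$ is less than $2$, and Sarem \cite{Sarem} extended this to geometrically finite groups. A general discrete group, however, may have no boundary at infinity to work with. In this paper we show that a purely algebraic finiteness condition can take the place of the boundary. Recall that a group is of {\em type $F_n$} if it has a classifying space with finite $n$-skeleton; type $F_2$ means finitely presented.

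We prove the following.

\begin{theorem}\label{thm:main}
Let $\Ga<\Aut(\B^n)$, $n\ge2$, be a torsion-free discrete subgroup of type $F_n$.
\begin{enumerate}[nolistsep]
\item If $A\subset M_\Ga$ has finite perimeter (for instance, is bounded by a hypersurface of finite area), then $A$ or its complement has finite volume. In particular, $M_\Ga$ has at most one end of infinite volume.
\item If $E\subset M_\Ga$ is a closed connected domain of infinite volume with compact smooth boundary, then $\pi_1(E)\to\Ga$ is surjective.
\end{enumerate}
\end{theorem}

Nothing is assumed here about the limit set, the critical exponent, the parabolic elements or the injectivity radius. The theorem produces a gap in the possible values of the homological dimension $\hd(\Ga)$, the largest $k$ such that $H_k(\Ga;V)\neq0$ for some $\Z\Ga$-module $V$. We say that a parabolic subgroup has {\em full rank} if it acts cocompactly on a horosphere.

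\begin{corollary}\label{cor:hd}
Let $\Ga$ be as in Theorem \ref{thm:main}. If $\Ga$ is not a uniform lattice and has no parabolic subgroup of full rank, then $\hd(\Ga)\le 2n-2$.
\end{corollary}

\begin{corollary}\label{cor:3}
\leavevmode
\begin{enumerate}[nolistsep]
\item If the fundamental group of a closed aspherical $(2n-1)$-manifold, $n\ge2$, is isomorphic to a discrete subgroup of $\mathrm{PU}(n,1)$, then it is virtually a lattice in the Heisenberg group.
\item No lattice in $\mathrm{PSL}(2,\C)$, uniform or not, is isomorphic to a discrete subgroup of $\mathrm{PU}(2,1)$.
\end{enumerate}
\end{corollary}

The bound $2n-2$ is attained, and neither Theorem \ref{thm:main}(1) nor Corollary \ref{cor:hd} holds for groups of type $F_{n-1}$; see Examples \ref{ex:hyperplane} and \ref{ex:cyclic}. Both statements also fail in real hyperbolic geometry, as uniform lattices of $\mathrm{O}(m-1,1)$ inside $\mathrm{O}(m,1)$ show. To our knowledge, Corollary \ref{cor:3}(2) is new even for closed hyperbolic $3$-manifolds; the survey \cite{Kapovich} describes what is known about the existence of complex-hyperbolic Kleinian groups and about their ends. For groups without parabolics, Connell, McReynolds and Wang \cite{CMW} bound $\hd(\Ga)$ in terms of $\delta(\Ga)$, and their bound gives $\hd(\Ga)\le 2n-2$ when $\delta(\Ga)<2n-2$.

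The proof of Theorem \ref{thm:main} starts, as in the general theory of ends of K\"ahler manifolds \cite{Gromov, Li, NR, DG}, by constructing a pluriharmonic function from a second end. The fibration theorems of that theory need further hypotheses, such as bounded geometry and a third end, and we do not use them. We study the critical points of the function instead. Proposition \ref{prop:nozeros} shows that type $F_n$ forbids critical points far out in the end, while the next theorem, which holds for every $\Ga$, shows that they must exist.

\begin{theorem}\label{thm:crit}
Let $\Ga<\Aut(\B^n)$, $n\ge2$, be a torsion-free discrete subgroup and let $y$ be a positive pluriharmonic function on $M_\Ga$. Then there is no nonempty open set $U\subset M_\Ga$ on which $y$ restricts to a proper submersion $U\to(0,y_0)$, where $0<y_0<\infty$.
\end{theorem}

This is an infinite-volume counterpart of the theorem of Liu \cite{Liu} (for $n=2$) and Koziarz--Mok \cite{KM} that a compact ball quotient admits no holomorphic submersion onto a hyperbolic curve. From \cite{KM} we borrow the idea of comparing a Chern class identity with the Schwarz lemma. The relation between critical points and finiteness properties comes from the work of Kapovich \cite{K98} and Llosa Isenrich--Py \cite{LP} on normal subgroups of lattices. Some other consequences and a conjecture are collected in section \ref{sec:remarks}.

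\section{Preliminaries}

This section fixes notation and describes the thin parts of complex-hyperbolic manifolds; general references are \cite{Bowditch, Kapovich}. Throughout, $n\ge2$, the subgroup $\Ga<\Aut(\B^n)$ is discrete and torsion-free, and $M=M_\Ga$. The letter $C$ stands for positive constants, which may change from line to line.

We write $dd^c=i\D\bar\D$ and $\om=-dd^c\log(1-|z|^2)$. The metric on $\B^n$ has sectional curvature in $[-4,-1]$, and its volume form is a constant multiple of $\om^n$. The norm of a $(1,0)$-form $\al$ is defined by $n\,i\al\wedge\bar\al\wedge\om^{n-1}=|\al|^2\om^n$. For a holomorphic function $F$ with partial derivatives $F_j$, this gives
\begin{equation}\label{eqn:norm}
|dF|^2=(1-|z|^2)\Big(\sum_j|F_j|^2-\Big|\sum_j z_jF_j\Big|^2\Big).
\end{equation}
A positive pluriharmonic function $y$ on $\B^n$ is the real part of a holomorphic map to the right half-plane. Let $F$ be the composition of this map with any conformal map from the half-plane onto the unit disk. By the Schwarz lemma,
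\begin{equation}\label{eqn:schwarz}
\frac{|\D y|^2}{y^2}=\frac{|dF|^2}{(1-|F|^2)^2}\le1 .
\end{equation}
In particular, $\log y$ is $2$-Lipschitz.

We identify functions and measures on $M$ with their lifts to $\B^n$. For $x\in M$, we let $B(x,R)$ be the ball {\em in $\B^n$} of radius $R$ about a lift of $x$. Every positive measure $\mu$ on $M$ satisfies the unfolding formula
\begin{equation}\label{eqn:unfold}
\int_M\mu(B(x,R))\,dx=\vol(B(0,R))\,\mu(M).
\end{equation}
Fix a smooth nonnegative radial kernel on $\B^n$, of total mass one and supported in radius less than $1$. Convolution with it defines an operator $\mathcal S$ on functions on $M$, which preserves integrals.

\begin{lemma}\label{lem:smooth}
If $f$ is a bounded function on $M$ of finite total variation $\int_M|df|$, then
\[
\int_M\sup_{B(x,1)}|d\mathcal Sf|\,dx+\int_M|\mathcal Sf-f|\le C\int_M|df| .
\]
\end{lemma}

\begin{proof}
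Let $c$ be the mean of $f$ on $B(x,2)$. Both $\sup_{B(x,1)}|d\mathcal Sf|$ and $\int_{B(x,1)}|\mathcal Sf-f|$ are at most $C\int_{B(x,2)}|f-c|$. By the Poincar\'e inequality on a ball in $\B^n$, this is at most $C\int_{B(x,2)}|df|$. Now integrate over $x$ and use (\ref{eqn:unfold}).
\end{proof}

Fix $\eps$ smaller than the Margulis constant. The components of the $\eps$-thin part of $M$ form a locally finite family, and each has connected boundary lying in the thick part. A component is either a relatively compact {\em tube} or a {\em cusp}. To describe a cusp $T$, use the Siegel domain
\[
\{(z,w)\in\C\times\C^{n-1}:\operatorname{Im}z>|w|^2\}\cong\B^n,
\]
with the parabolic fixed point at infinity. The stabilizer $P<\Ga$ of this point lies in $\mathcal H\rtimes \mathrm U(n-1)$, where $\mathcal H$ is the Heisenberg group. It commutes with the real translations of $z$ and acts on the coordinate $w$ by Euclidean isometries. We have $T=\widetilde T/P$, where $\widetilde T$ is the set of points moved less than $\eps$ by some nontrivial element of $P$. Displacements decrease strictly to zero as $\operatorname{Im}z$ grows, so
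\begin{equation}\label{eqn:cusp}
\widetilde T=\{\operatorname{Im}z>m(w)\}
\end{equation}
for a continuous function $m(w)>|w|^2$. On the closure of $\widetilde T$, the injectivity radius of $M$ does not depend on $\operatorname{Re}z$. The closure of $T$ is homeomorphic to $(\mathcal H/P)\times[0,\infty)$ and hence has one end.

By the Bieberbach theorem for $\mathcal H$ (see \cite{AX}), after a conjugation $P$ preserves a connected Lie subgroup $\mathcal V<\mathcal H$ and acts on it cocompactly, with a finite index subgroup acting by left translations. Thus $P$ has full rank exactly when $\mathcal V=\mathcal H$, or equivalently when $\D T$ is compact. In this case we call $T$ a {\em full cusp}; it has finite volume. Otherwise $\mathcal V$ projects to a proper $P$-invariant real subspace of $\C^{n-1}$, since the center of $\mathcal H$ is its commutator subgroup. Therefore:
\begin{equation}\label{eqn:notfull}
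\text{if $T$ is not full, then $P\cdot L\neq\C^{n-1}$ for every compact $L\subset\C^{n-1}$.}
\end{equation}

\begin{lemma}\label{lem:cusps}
A closed domain $E\subset M$ with compact boundary and finite volume agrees, outside a compact set, with a finite union of full cusps. If $\Ga$ is of type $F_n$, then $M$ has only finitely many full cusps.
\end{lemma}

\begin{proof}
The thick part of $E$ is compact, so $E$ meets only finitely many thin components. Up to a compact set, the closure of a cusp $T$ lies either inside $E$ or outside $E$, and in the first case $\D T$ is compact. This proves the first claim.

For the second, we may pass to a finite index subgroup which is neat in the adjoint representation \cite[Thm. 6.11]{Rag}. Then an element with a unipotent power is unipotent, so the parabolic subgroups of full rank are lattices in $\mathcal H$. The cross-section of a full cusp is now a circle bundle over a $(2n-2)$-torus, and its Betti numbers $b_{n-1}=b_n$ are positive by the Gysin sequence. Truncate $k$ full cusps along horospheres. The resulting manifold is homotopy equivalent to $M$; let $N$ be its boundary. The kernels of $H_{n-1}(N;\Q)\to H_{n-1}(M;\Q)$ and $H_n(N;\Q)\to H_n(M;\Q)$ are orthogonal under the intersection pairing of $N$, so the sum of their dimensions is at most $b_n(N)$. Hence $b_{n-1}(\Ga)+b_n(\Ga)\ge b_n(N)\ge k$.
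\end{proof}

The following two examples show the limits of our results.

\begin{example}[Hyperplane lattices]\label{ex:hyperplane}
A torsion-free uniform lattice in $\mathrm U(n-1,1)<\mathrm{PU}(n,1)$ acts cocompactly on a complex hyperplane $\B^{n-1}\subset\B^n$. It satisfies the hypotheses of Corollary \ref{cor:hd} and has homological dimension $2n-2$.
\end{example}

\begin{example}[Cyclic coverings]\label{ex:cyclic}
Llosa Isenrich and Py \cite{LP} found, for every $n\ge2$, torsion-free uniform lattices in $\mathrm{PU}(n,1)$ which map onto $\Z$ with kernel $\Ga$ of type $F_{n-1}$. Such a group $\Ga$ has no parabolics, and $M_\Ga$ has two ends of infinite volume. A closed hypersurface separating these ends is nonzero in $H_{2n-1}(\Ga;\Z)$.
\end{example}

\section{Generalities on $L^2$-Betti numbers}

We refer to \cite[Ch. 1 and 6]{Luck} for the material used here. For a compact submanifold $Z\subset M$, let $\beta_k(Z)$ be the $k$-th $L^2$-Betti number of the action of $\Ga$ on the preimage of $Z$ in $\B^n$. This is the dimension of $H_k(Z;\mathcal N\Ga)$, the homology with local coefficients in the group von Neumann algebra. If $Z$ is connected, it is also the $L^2$-Betti number of the regular covering of $Z$ whose deck group is the image of $\pi_1(Z)$ in $\Ga$. Dimension is additive in exact sequences, Poincar\'e--Lefschetz duality holds, and $\chi(Z)=\sum(-1)^k\beta_k(Z)$. Put $\beta(Z)=\sum_k\beta_k(Z)$.

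\begin{theorem}[L\"uck {\cite[Thm. 1.39]{Luck}}]\label{thm:luck}
Suppose that a closed manifold $Z$ fibers over the circle with connected fiber, and that $\pi_1(Z)\to\Z$ factors through an epimorphism $\pi_1(Z)\to H$. Then all $L^2$-Betti numbers of the $H$-covering of $Z$ vanish.
\end{theorem}

Let $N_1(X)$ denote the closed $1$-neighborhood of a set $X\subset M$.

\begin{theorem}[Cheeger--Gromov \cite{CG1, CG2}]\label{thm:chop}
There is $C=C(n)$ such that every compact $X\subset M$ lies in a compact codimension $0$ submanifold $W\subset N_1(X)$ whose boundary has second fundamental form bounded by $C$ and satisfies
\[
\area(\D W)\le C\vol(N_1(X)\setminus X),\qquad \beta(\D W)\le C\area(\D W).
\]
\end{theorem}

Apart from the last inequality, this is the chopping theorem \cite[Thm. 0.1]{CG2}, which needs a curvature bound but no bound on the injectivity radius. The last inequality follows as in \cite{CG1}. Namely, the preimage of $\D W$ in $\B^n$ is a complete hypersurface with bounded second fundamental form, so its curvature is bounded and its injectivity radius is bounded below. The mean value inequality then bounds pointwise the kernel of the projection onto $L^2$ harmonic forms, and the integral of its trace over $\D W$ is $\beta(\D W)$.

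For the rest of this section, assume that $\Ga$ is of type $F_n$. Choose a classifying space with finite $n$-skeleton and a homotopy equivalence from it to $M$, and let $K\subset M$ be the image of the $n$-skeleton. The set $K$ is compact.

\begin{lemma}\label{lem:euler}
Every compact codimension $0$ submanifold $W\subset M\setminus K$ satisfies $|\chi(W)|\le2\beta(\D W)$.
\end{lemma}

\begin{proof}
Take coefficients in $\mathcal N\Ga$ and let $k\le n$. Since $K\subset M\setminus\inter W$, the map $H_k(M\setminus\inter W)\to H_k(M)$ is onto. Hence the composition
\[
H_k(W)\to H_k(M)\to H_k(M,M\setminus\inter W)\cong H_k(W,\D W)
\]
is zero. The exact sequence of $(W,\D W)$ gives $\beta_k(W)\le\beta_k(\D W)$ and, together with duality, $\beta_{2n-k}(W)=\beta_k(W,\D W)\le\beta_{k-1}(\D W)$. Summing these inequalities proves the lemma.
\end{proof}

We apply the lemma twice. The first application concerns the bottom $\lambda_0(M)$ of the spectrum of the Laplacian. The idea of obtaining a spectral gap from $L^2$-Betti numbers is due to Bowen \cite{Bowen}, who assumed a vanishing condition for all finitely generated subgroups of $\Ga$; his theorem covers hyperbolic $3$-manifold groups.

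\begin{proposition}\label{prop:gap}
If $\Ga$ is of type $F_n$ and $M$ has infinite volume, then $\lambda_0(M)>0$.
\end{proposition}

\begin{proof}
Let $X$ be compact with $d(X,K)>1$, and take $W$ from Theorem \ref{thm:chop}. The Euler form of $M$ is a nonzero constant multiple of the volume form. So the Gauss--Bonnet--Chern formula and Lemma \ref{lem:euler} give
\[
\vol(X)\le\vol(W)\le C\big(|\chi(W)|+\area(\D W)\big)\le C\vol(N_1(X)\setminus X).
\]
Let $f\ge0$ be smooth, with compact support at distance more than $2$ from $K$. Put $g=\mathcal Sf$ and $g^+(x)=\sup_{B(x,1)}g$. For $X=\{g\ge t\}$, $t>0$, we have $N_1(X)\setminus X\subset\{g<t\le g^+\}$. Integrating over $t$ and using Lemma \ref{lem:smooth}, we get
\[
\int_M f=\int_M g\le C\int_M(g^+-g)\le C\int_M|df| .
\]
Taking $f=\phi^2$ shows that $\|\phi\|_2\le C\|d\phi\|_2$ for all test functions $\phi$ supported outside a fixed compact set. Thus $0$ is not in the essential spectrum. It is not an eigenvalue either, because the volume is infinite.
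\end{proof}

The second application needs a positivity property of zeros of holomorphic forms.

\begin{theorem}[Fulton--Lazarsfeld \cite{FL}]\label{thm:FL}
Let $\mathcal E$ be an ample vector bundle of rank $n$ on a projective variety. Every irreducible $n$-dimensional cone in the total space of $\mathcal E$ has positive intersection number with the zero section.
\end{theorem}

\begin{proposition}\label{prop:nozeros}
Let $\Ga$ be of type $F_n$, let $\widehat M\to M$ be a covering, and let $y$ be a pluriharmonic function on $\widehat M$. Let $W\subset\widehat M$ be a compact codimension $0$ submanifold which projects injectively into $M\setminus K$. Suppose that $y$ is constant on each component of $\D W$ and that $dy\ne0$ along $\D W$. Then $y$ has no critical points in $W$.
\end{proposition}

\begin{proof}
Let $Z$ be a component of $\D W$ and let $H$ be the image of $\pi_1(Z)$ in $\Ga$. The form $d^cy$ is closed, and its restriction to $Z$ vanishes nowhere, since it is nonzero on the tangent vector $J\nabla y$. As the form is defined on all of $\widehat M$, its period homomorphism factors through $H$. The group $H$ is finitely generated, so this homomorphism can be approximated by homomorphisms $H\to\Q$. Following Tischler \cite{Tischler}, we perturb $d^cy|_Z$ to a nowhere vanishing closed form with such rational periods. A multiple of the new form defines a fibration $Z\to S^1$ as in Theorem \ref{thm:luck}. Hence $\beta(\D W)=0$, and $\chi(W)=0$ by Lemma \ref{lem:euler}.

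The field $\nabla y$ is transverse to $\D W$, and the components of $\D W$ have zero Euler characteristic. By the Poincar\'e--Hopf theorem, the total index of $\nabla y$ in $W$ is $\chi(W)=0$. Equivalently, the graph over $W$ of the holomorphic form $\al=\D y$ has intersection number $0$ with the zero section of the holomorphic cotangent bundle $\mathcal E$.

Suppose that the zero set $Y$ of $\al$ in $W$ is nonempty. It is a compact analytic subset of $\inter W$. The bisectional curvature is negative, so $\mathcal E$ is Griffiths positive; hence $Y$ is projective and $\mathcal E|_Y$ is ample. As $t\to\infty$, the graphs of $t\al$ converge as cycles to the normal cone of the zero scheme of $\al$, see \cite[Rem. 5.1.1 and \S14.1]{Fulton}. This cycle is a nonempty sum, with positive multiplicities, of irreducible $n$-dimensional cones in $\mathcal E|_Y$. The intersection number with the zero section is unchanged in the limit, so it is positive by Theorem \ref{thm:FL}. This is a contradiction.
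\end{proof}

\section{Proof of Theorem \ref{thm:crit}}

In this section no finiteness condition is imposed on $\Ga$. We suppose that $y:U\to(0,y_0)$ is a proper submersion, and we show that the Schwarz inequality (\ref{eqn:schwarz}) then comes arbitrarily close to being an equality on entire unit balls. This will contradict the following lemma.

\begin{lemma}\label{lem:rigid}
If $n\ge2$, no holomorphic map $F$ from $\B^n$ to the unit disk satisfies $|dF|=1-|F|^2$ on a nonempty open set.
\end{lemma}

\begin{proof}
By analyticity, the equality would hold everywhere. Composing with automorphisms, we may assume that $F(0)=0$ and $dF(0)=dz_1$. By (\ref{eqn:norm}),
\begin{equation}\label{eqn:rigid}
(1-|z|^2)\Big(\sum_j|F_j|^2-\Big|\sum_j z_jF_j\Big|^2\Big)=(1-|F|^2)^2 .
\end{equation}
Expand both sides in $z,\bar z$ and compare the terms free of $\bar z$. This gives $F_1\equiv1$, so $F=z_1+g(z')$ with $z'=(z_2,\dots,z_n)$. Fix $z'$ with $0<|z'|<1$. Both sides of (\ref{eqn:rigid}) are polynomials in $z_1,\bar z_1$, so they agree for all $z_1\in\C$. The left side vanishes on a circle of radius $(1-|z'|^2)^{1/2}<1$, but the zero set of the right side is a circle of radius $1$.
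\end{proof}

Rescale $y$ so that $y_0=1$. The form $\al=\D y$ is closed and holomorphic, and has no zeros in $U$. Set
\[
G=\frac{|\al|^2}{y^2},\qquad u=\log|\al|^2,\qquad \si=\frac{i\al\wedge\bar\al}{|\al|^2},\qquad \om_\tau=\om+\tau\,dd^cu\quad(0\le\tau\le1).
\]
On $U$ we have $0<G\le1$, $0\le\si\le\om$, $\si^2=0$ and $n\,\si\wedge\om^{n-1}=\om^n$. For a smooth function $\psi$ on $(0,1)$,
\begin{equation}\label{eqn:ddc}
dd^c\psi(y)=y^2\psi''(y)\,G\,\si .
\end{equation}
Integrals of forms are taken over $U$ unless stated otherwise. Since $y$ is harmonic, its flux through the compact hypersurface $U\cap\{y=t\}$ is a positive number independent of $t\in(0,1)$. By the coarea formula, there is $c_0>0$ such that
\begin{equation}\label{eqn:flux}
\int\psi(y)\,G\,\om^n=c_0\int_0^1\psi(t)\,\frac{dt}{t^2}
\end{equation}
for every measurable $\psi\ge0$.

The next lemma is an explicit form of the vanishing of the top Chern class of $U$.

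\begin{lemma}\label{lem:chern}
On $U$, we have $dd^cu=\eta-\om-\si$ for a semipositive $(1,1)$-form $\eta$. Moreover, there is a smooth $(n-2,n-2)$-form $R$ such that
\[
\int_0^1\om_\tau^n\,d\tau=dd^c(\si\wedge R).
\]
\end{lemma}

\begin{proof}
Move the point under consideration to $0\in\B^n$. Multiplying $\al$ by a constant does not change $\si$ or $du$, so we may assume that $\al=dF$ with $dF(0)=dz_1$. Put $b_{kj}=F_{kj}(0)$ and $\lambda_k=\sum_jb_{kj}\,dz_j$. By (\ref{eqn:norm}),
\[
u=\log|F_1|^2-|z|^2-|z_1|^2+\sum_{k\ge2}\Big|\sum_jb_{kj}z_j\Big|^2+O(|z|^3).
\]
Thus, at the origin, $\D u=\lambda_1$ and $dd^cu=\eta-\om-\si$, where $\eta=i\sum_{k\ge2}\lambda_k\wedge\bar\lambda_k$.

Let $\gamma=i\,\D u\wedge\bar\D u$, and let $B$ be the $n\times(n-1)$ matrix $(b_{kj})_{k\ge1,\,j\ge2}$. Because $(b_{kj})$ is symmetric, the matrix of $\eta$ is $BB^*$. The restriction of $\eta+\gamma=i\sum_{k\ge1}\lambda_k\wedge\bar\lambda_k$ to the hyperplane $dz_1=0$ has matrix $\overline{B^*B}$. The identity
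\[
\det\big((1-\tau)I_n+\tau BB^*\big)=(1-\tau)\det\big((1-\tau)I_{n-1}+\tau B^*B\big)
\]
therefore says that
\[
\big((1-\tau)\om+\tau\eta\big)^n=n(1-\tau)\,\si\wedge\big((1-\tau)\om+\tau\eta+\tau\gamma\big)^{n-1}.
\]
Substituting $(1-\tau)\om+\tau\eta=\om_\tau+\tau\si$ and using $\si^2=\gamma^2=0$, we obtain, at every point of $U$,
\[
\om_\tau^n=n(1-2\tau)\,\si\wedge\om_\tau^{n-1}+n(n-1)\tau(1-\tau)\,\si\wedge\gamma\wedge\om_\tau^{n-2}.
\]
Since $\si=e^{-u}\,i\al\wedge\bar\al$ and $\al$ is closed, $\si\wedge\gamma=\si\wedge dd^cu+dd^c\si$. Hence
\[
\om_\tau^n=\frac{d}{d\tau}\Big(n\tau(1-\tau)\,\si\wedge\om_\tau^{n-1}\Big)+dd^c\Big(n(n-1)\tau(1-\tau)\,\si\wedge\om_\tau^{n-2}\Big).
\]
The first term on the right integrates to zero over $[0,1]$.
\end{proof}

Put $\xi=3\om+dd^cu$. This form is closed, and $\xi\ge\om+\eta$ by the lemma.

\begin{lemma}\label{lem:identity}
There is a smooth form $\nu$ of top degree on $U$, with $0\le\nu\le n\,G^{1/2}\,\xi^{n-1}\wedge\om$, such that
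\begin{equation}\label{eqn:identity}
\int\psi(y)\,(1-G)\,\om^n=\int y^2\psi''(y)\,\nu\qquad\text{for all }\psi\in C_c^\infty(0,1).
\end{equation}
\end{lemma}

\begin{proof}
We have $\int_0^1\om_\tau^n\,d\tau=\om^n+dd^cu\wedge\Theta$, where
\[
\Theta=\int_0^1\tau\sum_{j=0}^{n-1}\om_\tau^j\wedge\om^{n-1-j}\,d\tau .
\]
The form $\Theta$ differs from $\frac n2\om^{n-1}$ by an exact form. By (\ref{eqn:ddc}), $dd^c\psi(y)\wedge\si=0$. So Lemma \ref{lem:chern} and integration by parts give
\[
\int\psi(y)\,\om^n+\int\psi(y)\,dd^cu\wedge\Theta=0 .
\]
Since $u=\log G+2\log y$, formula (\ref{eqn:ddc}) also gives
\begin{equation}\label{eqn:logG}
dd^cu=dd^c\log G-2G\si .
\end{equation}
The form $\psi(y)G\si=\psi(y)y^{-2}\,i\al\wedge\bar\al$ is closed and compactly supported in $U$. Therefore
\[
2\int\psi(y)\,G\si\wedge\Theta=n\int\psi(y)\,G\si\wedge\om^{n-1}=\int\psi(y)\,G\,\om^n .
\]
Another integration by parts gives
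\[
\int\psi(y)\,dd^c\log G\wedge\Theta=\int y^2\psi''(y)\,(G\log G)\,\si\wedge\Theta .
\]
This proves (\ref{eqn:identity}) with $\nu=(-G\log G)\,\si\wedge\Theta$. Finally, $0\le-G\log G\le G^{1/2}$, and each form
\[
\si\wedge\om_\tau^j\wedge\om^{n-1-j}=\si\wedge\big((1-\tau)\om+\tau\eta\big)^j\wedge\om^{n-1-j}
\]
lies between $0$ and $\xi^{n-1}\wedge\om$.
\end{proof}

To use (\ref{eqn:identity}), we have to control $\nu$ as $y\to0$. We have no a priori bound on the geometry of the level sets, but the identity itself provides the estimate.

\begin{lemma}\label{lem:bound}
There is a constant $C$ such that $\int_{\{s\le y\le2s\}}\nu\le C/s$ for all $0<s\le1/4$.
\end{lemma}

\begin{proof}
Fix a smooth function $\zeta_0$ with values in $[0,1]$, equal to $1$ on $[1,2]$ and supported in $[1/2,3]$. Put $\zeta=\zeta_0(y/s)$. The constants below do not depend on $s$. For $2\le N\le4n$, the function $\psi(t)=\zeta_0(t/s)^N$ satisfies $|y^2\psi''(y)|\le C\zeta^{N-2}$. By (\ref{eqn:ddc}), it follows that $dd^c\zeta^N\le C\zeta^{N-2}\om$.

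By (\ref{eqn:logG}), $dd^c\log G\ge\xi-3\om$. Since $2\,dd^cG^{1/2}\ge G^{1/2}dd^c\log G$, we get
\[
G^{1/2}\xi\le2\,dd^cG^{1/2}+3\,G^{1/2}\om .
\]
Multiply this by $\zeta^N$ and by the closed positive form $\xi^{k-1}\wedge\om^{n-k}$, where $1\le k\le n-1$, and integrate by parts:
\[
\int\zeta^NG^{1/2}\,\xi^k\wedge\om^{n-k}\le C\int\zeta^{N-2}G^{1/2}\,\xi^{k-1}\wedge\om^{n-k+1}.
\]
Let $V=\int\zeta^{4n}\om^n$, which is finite by properness. By (\ref{eqn:flux}), the integral of $G\om^n$ over the support of $\zeta$ is at most $C/s$. Applying the last inequality $n-1$ times, and then the Cauchy--Schwarz inequality, we find
\begin{equation}\label{eqn:CS}
\int\zeta^{4n-2}\,\nu\le C\int\zeta^{2n}G^{1/2}\om^n\le C\,(V/s)^{1/2}.
\end{equation}
On the other hand, (\ref{eqn:identity}) with $\psi(y)=\zeta^{4n}$ gives
\[
V\le\frac Cs+C\int\zeta^{4n-2}\,\nu\le\frac Cs+C\,(V/s)^{1/2}.
\]
Hence $V\le C/s$, and the lemma follows from (\ref{eqn:CS}).
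\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Let $\kappa$ be a smooth nondecreasing function, equal to $0$ on $(0,1]$ and to $1$ on $[2,\infty)$. For $s\le1/8$, put $\psi(t)=t\,(\kappa(t/s)-\kappa(4t))$. This function is nonnegative and equals $t$ on $[2s,1/4]$. Its second derivative is supported in $[s,2s]\cup[1/4,1/2]$, and $|t^2\psi''(t)|\le Ct$. By Lemma \ref{lem:bound}, the right side of (\ref{eqn:identity}) is bounded independently of $s$. Letting $s\to0$, we obtain
\begin{equation}\label{eqn:finite}
\int_{U\cap\{y\le1/4\}}y\,(1-G)\,\om^n<\infty .
\end{equation}

Let $U'=U\cap\{y\le e^{-2}/4\}$ and $a(x)=\int_{B(x,1)}(1-G)\,\om^n$. If $x\in U'$, then $e^{-2}y(x)\le y\le1/4$ on $B(x,1)$, because $\log y$ is $2$-Lipschitz. By properness, $U\cap\{y\le1/4\}$ is closed in $M$, so the projection of $B(x,1)$, being connected, stays in $U$. Thus (\ref{eqn:unfold}) and (\ref{eqn:finite}) show that $\int_{U'}a\,y\,\om^n<\infty$. But $\int_{U'}y\,\om^n\ge\int_{U'}y\,G\,\om^n=\infty$ by (\ref{eqn:flux}). Hence there are points $x_j$ with $a(x_j)\to0$.

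Move a lift of $x_j$ to $0\in\B^n$, and choose the corresponding map $F^{(j)}$ in (\ref{eqn:schwarz}) so that $F^{(j)}(0)=0$. By Montel's theorem, a subsequence converges to a holomorphic map $F$ from $\B^n$ to the unit disk. Since $a(x_j)\to0$, we have $|dF|=1-|F|^2$ on $B(0,1)$. This contradicts Lemma \ref{lem:rigid}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

It remains to produce a pluriharmonic function with compact level sets. The only difficulty comes from cusps that are not full.

\begin{lemma}\label{lem:proper}
Let $\Ga$ be any torsion-free discrete subgroup of $\Aut(\B^n)$ with $\lambda_0(M)>0$. Suppose that $A\subset M$ has finite perimeter and that both $A$ and $M\setminus A$ have infinite volume. Then there is a pluriharmonic function $y:M\to(0,1)$ such that:
\begin{enumerate}[nolistsep]
\item $\inf_Ay=0$;
\item $y$ is bounded away from $0$ on each full cusp;
\item for every $0<t<1/2$, the set $X_t=\{t\le y\le1-t\}$ is contained in the union of a compact set and finitely many full cusps.
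\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be the indicator function of $M\setminus A$. The function $\mathcal Sf$ takes values in $[0,1]$ and has bounded gradient. By Lemma \ref{lem:smooth}, $d\mathcal Sf$ and $\mathcal Sf-f$ are in $L^1$, and hence in $L^2$. Since $\lambda_0(M)>0$, the Dirichlet energy has a unique minimizer $y$ in $\mathcal Sf+W^{1,2}(M)$. It is harmonic, and $0\le y\le1$ because truncation does not increase the energy. As $y-f\in L^2$ and both sets have infinite volume, (1) holds and $y$ is nonconstant. So $0<y<1$. A harmonic function of finite energy on a complete K\"ahler manifold is pluriharmonic \cite{Gromov, Li}.

The function $y(1-y)\le|y-f|$ is in $L^2$, and it is Lipschitz by (\ref{eqn:schwarz}). It follows that
\begin{equation}\label{eqn:thick}
\text{$X_t$ meets the $\eps'$-thick part of $M$ in a compact set, for all $t,\eps'>0$.}
\end{equation}
By (\ref{eqn:cusp}), a lifted cusp $\widetilde T$ is the union of the half-planes
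\[
\Pi_w=\{(z,w):\operatorname{Im}z>m(w)\},\qquad w\in\C^{n-1}.
\]
On each of them $y$ is a bounded harmonic function of $z$. So its values lie between its infimum and its supremum on the line $\D\Pi_w\subset\D\widetilde T$. If $T$ is full, then $\D T$ is compact, and (2) follows.

To prove (3), let $Q$ be the compact set in which $X_{t/2}$ meets the $\eps$-thick part. Suppose that the boundary of a thin component $T$ misses $Q$. As $\D T$ is connected, either $y<t/2$ on $\D T$ or $y>1-t/2$ on $\D T$. By the maximum principle, applied to the tube or to the half-planes, $T$ misses $X_t$. Only finitely many thin components remain, and tubes are relatively compact. So it suffices to show that $X_t\cap T$ is relatively compact for each cusp $T$ that is not full.

Choose a compact subset of $\D\widetilde T$ which projects onto $Q\cap\D T$, and let $L\subset\C^{n-1}$ be the set of its $w$-coordinates. If $w\notin P\cdot L$, then the projection of $\D\Pi_w$ misses $Q$, so either $y\le t/2$ on $\Pi_w$ or $y\ge1-t/2$ on $\Pi_w$. Thus every point of $X_t\cap T$ has a lift $(z,w)$ with $w\in L$. By (\ref{eqn:notfull}), we can fix $w_0\notin P\cdot L$. As $\operatorname{Im}z\to\infty$, the distance from $(z,w)$ to $(z,w_0)$ tends to $0$, uniformly in $w\in L$ and in $\operatorname{Re}z$; this is seen by applying real translations and the isometries $(z,w)\mapsto(r^2z,rw)$. Since $y$ is Lipschitz, $(z,w)$ does not lie over $X_t$ once $\operatorname{Im}z$ exceeds some constant $b$. So $X_t\cap T$ is contained in the projection of
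\[
\{(z,w):w\in L,\ m(w)\le\operatorname{Im}z\le b\}.
\]
On this set the injectivity radius does not depend on $\operatorname{Re}z$, and hence is bounded below. Now apply (\ref{eqn:thick}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We prove both parts at once. If (1) fails for a set $A$, put $\widehat M=\widehat E=M$. If (2) fails for a domain $E$, let $\widehat M\to M$ be the covering corresponding to the image of $\pi_1(E)$. Then $E$ lifts homeomorphically to a domain $\widehat E\subset\widehat M$, and we put $A=\widehat E$. The covering is nontrivial, so the complement of $A$ contains another component of the preimage of $E$ and has infinite volume.

In both cases, $\widehat E$ has compact (possibly empty) boundary, contains $A$, and projects homeomorphically onto a closed domain in $M$. The bottom of the spectrum does not decrease under coverings, so $\lambda_0(\widehat M)\ge\lambda_0(M)>0$ by Proposition \ref{prop:gap}. Let $y$ be the function given by Lemma \ref{lem:proper} for $A\subset\widehat M$.

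A full cusp of $\widehat M$ either meets $\widehat E$ in a relatively compact set or represents an end of $\widehat E$ of finite volume. By Lemma \ref{lem:cusps}, applied to $M$, there are only finitely many cusps of the second kind. Hence we can choose $y_0\in(0,1/2)$ such that $y>y_0$ on these cusps, on $\D\widehat E$, and on the part of $\widehat E$ lying over $K$. The set
\[
U=\widehat E\cap\{y<y_0\}
\]
is open and projects injectively into $M\setminus K$. By Lemma \ref{lem:proper}, it is nonempty and $y:U\to(0,y_0)$ is proper.

For regular values $a<b$ in $(0,y_0)$, Proposition \ref{prop:nozeros} applies to $W=U\cap\{a\le y\le b\}$. By Sard's theorem these sets exhaust $U$, so $y$ has no critical points in $U$. This contradicts Theorem \ref{thm:crit} for $\widehat M$.
\end{proof}

We finish the section by deriving the two corollaries.

\begin{proof}[Proof of Corollary \ref{cor:hd}]
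The manifold $M$ is noncompact. Exhaust it by compact smooth domains $W_j$ whose complements have no relatively compact components. There are no full cusps, so by Lemma \ref{lem:cusps} every component of $E_j=M\setminus\inter W_j$ has infinite volume. By Theorem \ref{thm:main}, $E_j$ is connected and $\pi_1(E_j)\to\Ga$ is onto. In other words, the pair $(M,E_j)$ is $1$-connected. For every $\Z\Ga$-module $V$ and every $k\ge2n-1$, duality and excision give
\[
H_k(W_j;V)\cong H^{2n-k}(W_j,\D W_j;V)\cong H^{2n-k}(M,E_j;V)=0 .
\]
Passing to the direct limit, we get $H_k(\Ga;V)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:3}]
(1) Such a group is torsion-free, is of type $F_n$, and has homological dimension $2n-1$. By Corollary \ref{cor:hd}, it contains a parabolic subgroup $P$ of full rank. Since $H_{2n-1}(P;\Z/2)\neq0$, the corresponding covering of the $(2n-1)$-manifold is compact. So $P$ has finite index.

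(2) Suppose that such a discrete subgroup $\Ga<\mathrm{PU}(2,1)$ exists. By Selberg's lemma we may assume that it is torsion-free, and by (1) the lattice is not uniform. Then $\Ga\cong\pi_1(Y)$, where $Y$ is a compact oriented aspherical $3$-manifold whose boundary is a nonempty union of incompressible tori. These tori give pairwise nonconjugate maximal virtually nilpotent subgroups $P\cong\Z^2$. Each $P$ is therefore the full stabilizer in $\Ga$ of a parabolic fixed point in $\D\B^2$, and these points are pairwise inequivalent.

Put the fixed point of $P$ at infinity in the Siegel domain. If an element of $P$ acted on the $w$-plane as a nontrivial rotation, then $P$ would fix its center $w_0$. It would then act properly on the half-plane $\{w=w_0\}$ by real translations, which is impossible for $\Z^2$. So $P$ is a lattice in a $2$-dimensional subgroup $\mathcal V<\mathcal H$, and the quotient of a horosphere by $P$ is $T^2\times\R$. The subgroup $\mathcal V$ is normal, and conjugation by $\mathcal H$ preserves its area. Hence the orbits of $\mathcal V$ in a given horosphere project to flat tori of equal area, and this area tends to $0$ as the horosphere shrinks. A flat torus of small area has a short essential loop, so small horoballs lie in the thin part. We thus obtain disjoint embedded horoball quotients $T^2\times\R\times(0,\infty)$ in $M$, one for each torus of $\D Y$. Let $M_0$ be their complement. The pair $(M_0,\D M_0)$ is homotopy equivalent to $(Y,\D Y)$.

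Represent the fundamental class of $Y$ in $H_3(M_0,\D M_0;\Z)\cong H^1_c(M_0;\Z)$ by a compact cooriented hypersurface $\Sigma$ with $\D\Sigma\subset\D M_0$. Every loop has zero intersection number with $\Sigma$. Indeed, otherwise $\Sigma$ would lift to the associated infinite cyclic covering, whose relative $H_3$ vanishes because the corresponding covering of $Y$ is connected and noncompact. So there is a locally constant function $j:M_0\setminus\Sigma\to\Z$ which jumps by $1$ across $\Sigma$. In each boundary component $T^2\times\R$, the cycle $\D\Sigma$ generates $H_2$, so $j$ takes different values at the two ends.

Extend $j$ to the horoball quotients so that it is constant along the geodesic rays going out the cusps. It jumps only along $\Sigma$ and along the rays issuing from $\D\Sigma$. This hypersurface has finite area, since the rays converge exponentially. For a suitable integer $k$, both $A=\{j\ge k\}$ and its complement contain a region $T^2\times(\text{half-line})\times(0,\infty)$, which has infinite volume. This contradicts Theorem \ref{thm:main}(1).
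\end{proof}

\section{Further remarks}\label{sec:remarks}

Since $\mathrm{PSL}(2,\C)\cong\mathrm{SO}_0(3,1)<\mathrm{PU}(3,1)$, Corollary \ref{cor:3} determines the least $n$ for which a lattice in $\mathrm{PSL}(2,\C)$ embeds discretely in $\mathrm{PU}(n,1)$: it is always $3$. Corollary \ref{cor:hd} excludes many other groups.

\begin{proposition}
Let $\Ga<\Aut(\B^n)$, $n\ge2$, be a discrete subgroup which is Gromov-hyperbolic as an abstract group. Then either $\Ga$ is a uniform lattice, or its Gromov boundary has topological dimension at most $2n-3$.
\end{proposition}

\begin{proof}
We may assume that $\Ga$ is torsion-free. Then it has a finite classifying space, so its homological and cohomological dimensions agree. It contains no $\Z^2$, and hence no parabolic subgroup of full rank. By \cite{BM}, the dimension of the boundary is one less than the cohomological dimension. Now apply Corollary \ref{cor:hd}.
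\end{proof}

Theorem \ref{thm:main} also has consequences for lattices themselves. The next statement should be compared with \cite{DG}, which treats quasiconvex subgroups, and with \cite{K98, LP}, which treat kernels of homomorphisms.

\begin{proposition}
Let $\Lambda<\Aut(\B^n)$, $n\ge2$, be a torsion-free uniform lattice and let $\Ga<\Lambda$ be a subgroup of type $F_n$. Then the coset graph of $\Ga$ in $\Lambda$ has at most one end. In particular, $\Lambda$ does not split over $\Ga$.
\end{proposition}

\begin{proof}
The coset graph is quasi-isometric to $M_\Ga$. The injectivity radius of $M_\Ga$ is bounded below, so all its ends have infinite volume, and Theorem \ref{thm:main} applies. A nontrivial splitting over $\Ga$ would give the coset graph at least two ends.
\end{proof}

Regarding the critical exponent, recall that $\lambda_0(M_\Ga)=\delta(\Ga)(2n-\delta(\Ga))$ when $\delta(\Ga)\ge n$, see \cite{Corlette}. So Proposition \ref{prop:gap} says that a torsion-free discrete group of type $F_n$ with $\delta(\Ga)=2n$ is a lattice. The groups of Example \ref{ex:cyclic} have $\delta(\Ga)=2n$, so type $F_{n-1}$ does not suffice here either.

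Finally, without a finiteness condition there can be several ends of infinite volume, but the only examples we know come from subgroups of lattices. We expect that there are no others.

\begin{conjecture}
Let $\Ga<\Aut(\B^n)$, $n\ge2$, be a torsion-free discrete subgroup. If $M_\Ga$ has at least two ends of infinite volume, then $\Ga$ is contained in a lattice of $\Aut(\B^n)$.
\end{conjecture}

\end{document}
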